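# Late first primes for every modulus, and Ruzsa's conjecture on almost-complements of the primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p(q,a)$ be the least prime congruent to $a$ modulo $q$. We prove that for every $\lambda$ and every sufficiently large $q$, a positive proportion of the reduced classes satisfy $p(q,a)>\lambda\varphi(q)\log q$. This answers a question of Erdős in a strong form. The result is uniform in $\lambda$ and gives $\max_a p(q,a)\gg\varphi(q)\log q\log\log q$ for all large $q$. It was not previously known that $\max_a p(q,a)/(\varphi(q)\log q)\to\infty$. The same argument proves Ruzsa's conjecture that if almost every integer is a prime plus an element of $B$, then $B(X)/\log X\to\infty$.

## 1. Introduction

We write $\log_j$ for the $j$-fold iterated logarithm, $\omega(n)$ for the number of distinct prime factors of $n$, and $\mathbb P$ for the set of primes. Implied constants are absolute. In each theorem $c,C>0$ are suitable absolute constants, and
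$$\delta(\lambda)=\exp(-e^{C\lambda}).$$

### 1.1. The least prime in a progression

Put $P(q)=\max_{(a,q)=1}p(q,a)$. The prime number theorem gives $P(q)\ge(1+o(1))\varphi(q)\log q$. The best previous results I know are the following.

* **All moduli.** Pomerance [Po] proved $P(q)\ge(e^\gamma+o(1))\varphi(q)\log q$, with $\gamma$ Euler's constant. He also showed that $P(q)/(\varphi(q)\log q)\to\infty$ outside a sparse set of moduli with many prime factors. The expected statement for all $q$ (see [LPS, §1]) remained open.

* **Almost all moduli.** Li, Pratt and Shakan [LPS] proved
$$P(q)\gg_\varepsilon\varphi(q)\log q\,\frac{\log_2q\log_4q}{\log_3q}\quad\text{if}\quad\omega(q)\le\exp\Big(\big(\tfrac12-\varepsilon\big)\frac{\log_2q\log_4q}{\log_3q}\Big).$$

* **Many classes.** Erdős [Er] found a constant $\eta>0$ such that, for infinitely many $q$, we have $p(q,a)>(1+\eta)\varphi(q)\log q$ for $\gg\varphi(q)$ classes. Whether this holds for all large $q$ is Problem 971 in [Bl]. I recall an informal proposal to treat some small $\eta$ by second and third moments, but know of no result for arbitrary $\eta$.

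Under a uniform Hardy–Littlewood conjecture, Leung showed that $p(q,a)/(\varphi(q)\log q)$ has an exponential limit law (see [HLS, §1]).

**Theorem 1.** *Let $q$ be sufficiently large and $1\le\lambda\le c\log_2q$.*

*(a) At least $\delta(\lambda)\varphi(q)$ reduced classes $a\bmod q$ satisfy $p(q,a)>\lambda\varphi(q)\log q$. In particular, for all large $q$,*
$$P(q)\gg\varphi(q)\log q\log_2q.$$

*(b) For each integer $h$ with $0\le hq\le\lambda\varphi(q)\log q$, at least $\delta(\lambda)q/\log q$ reduced classes satisfy $hq<p(q,a)\le(h+1)q$.*

The bound for $P(q)$ exceeds that of [LPS] and needs no hypothesis on $q$. For fixed $\lambda$, part (b) is sharp up to a constant, since the interval contains $(1+o(1))q/\log q$ primes. Summing over $h$ shows that $p(q,a)/(\varphi(q)\log q)$ lies in any prescribed open subinterval of $(0,\infty)$ for a positive proportion of the classes.

For the moduli treated in [LPS], which have density one, we gain more.

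**Theorem 2.** *If $q$ is sufficiently large and $\omega(q)\le\exp\big(\frac12\log_2q\log_4q/\log_3q\big)$, then*
$$P(q)\gg\varphi(q)\log q\,\frac{(\log_2q)^2\log_4q}{(\log_3q)^2}.$$

This is the analogue of the recent bound for long prime gaps in [O1].

### 1.2. Almost-complements of the primes

For $B\subset\mathbb Z_{\ge0}$ let $B(X)=|B\cap[0,X]|$. For every function $\psi\to\infty$, Ruzsa [Ru] constructed a set with $B(X)=O(\psi(X)\log X)$ such that $\mathbb P+B$ has density one. His Conjecture 1 says that density one forces $B(X)/\log X\to\infty$.

Radomskii [Ra] recently proved $B(X)\gg\log X\log_2X$ when $\mathbb P+B$ contains *all* large integers. That settles Ruzsa's weaker Conjecture 2. He notes that his argument does not give Conjecture 1.

**Theorem 3.** *Let $X$ be sufficiently large and $1\le\lambda\le c\log_2X$. If $B(X)\le\lambda\log X$, then at least $\delta(\lambda)X$ integers in $[1,X]$ lie outside $\mathbb P+B$. Consequently, if $\mathbb P+B$ has density one, then $B(X)/\log X\to\infty$.*

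By Ruzsa's construction, the last assertion is best possible.

### 1.3. The general statement

Theorems 1 and 3 follow from a result about arbitrary shifts.

**Theorem 4.** *Let $X$ be sufficiently large, $1\le\lambda\le c\log_2X$, and $\mathcal H\subset\mathbb Z\cap[-X^2,X^2]$.*

*(a) Let $1\le q\le X$ and suppose $|\mathcal H|\le\lambda\frac{\varphi(q)}q\log X$. Then for at least $\delta(\lambda)\frac{\varphi(q)}qX$ integers $n\in[1,X]$ coprime to $q$, the set $n+\mathcal H$ contains no prime.*

*(b) Suppose $0\notin\mathcal H$ and $\sum_{b\in\mathcal H}|b|/\varphi(|b|)\le\lambda\log X$. Let $I=(y,y']\subset(0,X]$ contain $\pi(I)\ge X/(\log X)^3$ primes. Then for at least $\delta(\lambda)\pi(I)$ primes $n\in I$, the set $n+\mathcal H$ contains no prime.*

For example, take $\mathcal H=\{b:0<|b|\le\lambda\log X\}$ in (b), with $4\lambda$ in place of $\lambda$. Then a proportion $\exp(-e^{O(\lambda)})$ of the primes up to $X$ have no other prime within distance $\lambda\log X$. This is a two-sided, uniform version of the main theorem of [O2].

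### 1.4. Method and credit

The starting point is the idea of Haddad, Leung and Sabuncu [HLS]. They take the residue $a$ as the variable of a multidimensional sieve for the forms $a+qh$. The sieve then needs only the distribution of reduced residues, or of primes in $(hq,(h+1)q]$, to small moduli. It needs no information about primes modulo $q$, and so it works for every $q$. They use this to find classes in which primes arrive early. We use it to find classes in which primes arrive late.

For that we need a weight that repels primes. The idea of truncating a product of divisor sums that vanish at primes is due to OpenAI [O1]. Radomskii [Ra] adapted it to large shifts by discarding primes that divide their differences. Those results assert the existence of one good translate. In [O2] a related weight and a fourth moment give a positive proportion, for fixed $\lambda$ and shifts filling an interval, by averaging singular series.

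The new ingredient here is a fourth-moment estimate that is uniform in the shifts, in $q$ and in $\lambda$. We build the weight from orthogonal dyadic pieces and compare it exactly with a model of independent random variables. No singular series appears.

Besides Chebyshev's and Mertens' estimates and the prime number theorem with its classical error term, we use three standard facts.

**(F1)** If $\log Y/\log Z$ is sufficiently large, then $\gg Y/\log Z$ integers in $(Y,2Y]$ have no prime factor $\le Z$. This follows from the fundamental lemma of the sieve.

**(F2)** There is $c_1>0$ such that for every large $y$ there is a number $p_y$, either $1$ or a prime, with
$$\sum_{\substack{m\le y^{1/3}\\(m,p_y)=1}}\max_{(a,m)=1}\Big|\pi(y;m,a)-\frac{\pi(y)}{\varphi(m)}\Big|\ll y\,e^{-c_1\sqrt{\log y}}.$$
See [Ma, proof of Theorem 3.2]. We need this only for Theorems 4(b) and 1(b).

**(F3)** If $u=\log H/\log z\to\infty$ and $z\ge(\log H)^2$, then at most $Hu^{-(1+o(1))u}$ integers up to $H$ are $z$-smooth [CEP]. We need this only for Theorem 2.

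## 2. The sieve proposition

From now on $X$ is sufficiently large and
$$L=\log X,\qquad Z=L^{10},\qquad K=L^{1/8}.$$

**Proposition 5.** *There is an absolute constant $c_0\in(0,1)$ with the following property. Let $M$ be an integer with $1\le M\le\frac1{10}\log L$. Let $b_1,\dots,b_k\in[-X^2,X^2]$ be distinct integers, where*
$$k\le c_0ML/\log L.$$
*Let $\mathcal E$ be a set of at most $L^3$ primes. Let $\mathcal P$ consist of the primes in $(Z,X^{1/20}]$ that lie outside $\mathcal E$ and divide no $b_i-b_{i'}$ with $i\ne i'$. Let $\mathcal D$ be the set of squarefree products of primes of $\mathcal P$, including $1$.*

*Let $\mathcal A$ be a finite set of integers, $N>0$ and $\kappa\in\{0,1\}$. For $d\in\mathcal D$ put*
$$R(d)=\max_{d_1\cdots d_k=d}\Big|\#\{n\in\mathcal A:\ d_i\mid n+b_i\text{ for all }i\}-N\prod_{p\mid d}\frac1{p-\kappa}\Big|,$$
*and assume that*
$$\sum_{d\in\mathcal D,\ d\le X^{1/5}}K^{\omega(d)}R(d)\le N\exp(-L^{1/3}).\tag{1}$$
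*Then for at least $N\exp(-3^M)$ elements $n\in\mathcal A$, every $n+b_i$ is divisible by a prime of $\mathcal P$.*

If $k=0$, only $d=1$ occurs, and (1) gives $|\mathcal A|\ge N/2$. So assume $k\ge1$. Note that $k\le L$ and $2^M\le L^{1/10}$, and that only $O(L^3)$ primes of $(Z,X^{1/20}]$ are missing from $\mathcal P$.

### 2.1. An independent model

For $p\in\mathcal P$ and $d\in\mathcal D$ put
$$\beta(p)=\frac1{p-\kappa-k},\qquad\beta(d)=\prod_{p\mid d}\beta(p).$$
Thus $1/p\le\beta(p)\le2/p$ and $\beta(p)=1/p+O(L/p^2)$.

Let $x=(x_p)_{p\in\mathcal P}$ have independent coordinates in $\{0,1\}$ with
$$\Pr(x_p=1)=\frac{\beta(p)}{1+\beta(p)}.$$
Let $x_1,\dots,x_k$ be independent copies of $x$, with coordinates $x_{i,p}$. Let $\Omega$ be the event that $\sum_ix_{i,p}\le1$ for every $p$. Then
$$\Pr(\Omega^c)\le k^2\sum_{p\in\mathcal P}\beta(p)^2\ll k^2/Z=o(1).\tag{2}$$

Conditionally on $\Omega$, different primes remain independent, and
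$$\Pr(x_{i,p}=1\mid\Omega)=\frac{\beta(p)}{1+k\beta(p)}=\frac1{p-\kappa}.\tag{3}$$
So the conditioned model has exactly the densities that appear in $R(d)$.

Define
$$\xi_p(x)=\beta(p)-(1+\beta(p))x_p,\qquad\xi_d=\prod_{p\mid d}\xi_p.$$
Then $\xi_p=\beta(p)$ if $x_p=0$, and $\xi_p=-1$ if $x_p=1$. We have $\mathbb E\xi_p=0$ and $\mathbb E\xi_p^2=\beta(p)$. Hence the $\xi_d$ are orthogonal, and
$$\mathbb E\xi_d^2=\beta(d)=\xi_d(0).$$

### 2.2. Dyadic pieces

Fix a smooth function $w:\mathbb R\to[0,1]$, supported in $(\frac12,1)$ and equal to $1$ on $[0.6,0.9]$. For $1\le j\le M$ put
$$\ell_j=\frac{2^{-j}L}{20},\qquad u_j=\sum_{d\in\mathcal D}w\Big(\frac{\log d}{\ell_j}\Big)\xi_d,\qquad v_j=\frac{u_j}{u_j(0)}.$$

**Lemma 6.** *We have $u_j(0)>0$, and there is an absolute constant $A\ge1$ such that:*

1. *$v_j(0)=1$, $\mathbb Ev_j=0$, and $\mathbb Ev_jv_{j'}=0$ for $j\ne j'$.*
2. *$\mathbb E|v_j|^\nu\le A2^j(\log L)/L$ for $\nu=2,3,4$.*
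3. *$\mathbb E[v_j^2\mid x_p=1]\le1$ for every $p\in\mathcal P$.*
4. *$v_j(x)=\sum_{m\in\mathcal D,\ m\le e^{\ell_j}}\theta_j(m)\prod_{p\mid m}x_p$ with $|\theta_j(m)|\le A$.*

*Proof.* Write $\ell=\ell_j$ and $V=\ell/\log Z$. Then $\ell\ge L^{9/10}/20$ and $1/V=200\cdot2^j(\log L)/L$. Mertens' theorem gives
$$\sum_{p\in\mathcal P,\ p\le e^\ell}\beta(p)\le\log V+O(1),\qquad\text{and hence}\qquad\sum_{d\in\mathcal D,\ d\le e^\ell}\beta(d)\ll V.\tag{4}$$

Let $(Y,2Y]\subset[e^{0.6\ell},e^{0.9\ell}]$. By (F1), this interval contains $\gg Y/\log Z$ integers with no prime factor $\le Z$. Only $O(YL^3/Z)$ of these are divisible by the square of a prime or by a prime missing from $\mathcal P$. So the interval contributes $\gg1/\log Z$ to $u_j(0)=\sum_dw(\log d/\ell)\beta(d)$. There are $\gg\ell$ disjoint such intervals, whence
$$u_j(0)\gg V.\tag{5}$$

*Part 1.* The sums $u_j$ involve disjoint sets of integers $d>1$, so this follows from orthogonality.

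*Part 4.* Expand each $\xi_d$. Since $\omega(m)\le L$, we have $\prod_{p\mid m}(1+\beta(p))\le2$. By (4) and (5),
$$|\theta_j(m)|\le\frac2{u_j(0)}\sum_{d\in\mathcal D,\ d\le e^\ell,\ m\mid d}\beta(d/m)\ll1.$$

*Part 3.* When $x_p=1$,
$$u_j=\sum_{d\in\mathcal D,\ p\nmid d}\Big(w\Big(\frac{\log d}\ell\Big)-w\Big(\frac{\log pd}\ell\Big)\Big)\xi_d.$$
The coefficients lie in $[-1,1]$ and vanish for $d>e^\ell$. Orthogonality, (4) and (5) give $\mathbb E[v_j^2\mid x_p=1]\ll1/V=o(1)$.

*Part 2.* In the same way $\mathbb Ev_j^2\ll1/V$. The case $\nu=3$ follows from $\nu=2,4$ by Cauchy–Schwarz. By (5), it remains to show that $\mathbb Eu_j^4\ll V^3$.

Fourier inversion applied to $e^yw(y)$ gives a Schwartz function $\widetilde w$ with $w(y)=\int\widetilde w(t)e^{-(1+it)y}\,dt$. Therefore
$$u_j=\int_{\mathbb R}\widetilde w(t)\,\Pi_t\,dt,\qquad\Pi_t=\prod_{p\in\mathcal P}(1+p^{-s}\xi_p),\qquad s=\frac{1+it}\ell.$$
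For complex $\alpha$ with $|\alpha|\le1$, and with $\beta=\beta(p)$,
$$\mathbb E|1+\alpha\xi_p|^4=\frac{|1+\alpha\beta|^4+\beta|1-\alpha|^4}{1+\beta}\le\min\Big\{e^{3\beta+\beta|1-\alpha|^4},\ e^{30\beta|\alpha|}\Big\}.$$
The first bound uses $|1+\alpha\beta|\le1+\beta$. The second uses $(1+y)^4\le1+15y$ for $0\le y\le1$.

Put $T=\max(2,e^{1/|s|})\le e^\ell$. For $p\in\mathcal P$ with $p\le T$ we use the first bound. Here $|1-p^{-s}|\le|s|\log p\le1$, so the sum of $\beta(p)|1-p^{-s}|^4$ over these primes is $O(1)$. By (4), they contribute a factor $O(V^3)$ to $\mathbb E|\Pi_t|^4$.

For $p>T$ we use the second bound, together with
$$\sum_{p>T}p^{-1-1/\ell}\le\log\frac\ell{\log T}+O(1)\le\log|1+it|+O(1).$$
Altogether $\mathbb E|\Pi_t|^4\ll V^3|1+it|^{60}$. Minkowski's inequality now gives
$$(\mathbb Eu_j^4)^{1/4}\ll V^{3/4}\int|\widetilde w(t)|\,|1+it|^{15}\,dt\ll V^{3/4}.\qquad\square$$

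We take $c_0=1/(100A)$. Then
$$k\,\mathbb E|v_j|^\nu\le\frac{M2^j}{100}\qquad(\nu=2,3,4).\tag{6}$$

### 2.3. The weight

Put $g_0=1$ and $\tau_0=0$. For $1\le j\le M$ put $g_j=-v_j/M$ and $\tau_j=2^{-j}$. The function $f=\sum_{j=0}^Mg_j$ satisfies $f(0)=0$.

For a tuple $\mathbf j$ with entries in $\{0,\dots,M\}$, let $\tau(\mathbf j)=\sum_i\tau_{j_i}$. Define
$$\Phi=\prod_{i=1}^kf(x_i)=\sum_{\mathbf j}\prod_{i=1}^kg_{j_i}(x_i),\qquad\Psi=\sum_{\tau(\mathbf j)\le1}\ \prod_{i=1}^kg_{j_i}(x_i).$$
Our sieve weight is $\Psi^2$. Let $\Psi_i$ be the function obtained from $\Psi$ by setting $x_i=0$. Finally put
$$\sigma_j=\mathbb Eg_j^2,\qquad\sigma=\sum_{j=0}^M\sigma_j=\mathbb Ef^2\ge1,\qquad Q=\sigma^k=\mathbb E\Phi^2\ge1.$$

**Lemma 7.** *We have*
$$\mathbb E[\Psi^2\mathbf 1_\Omega]\ge0.6\,Q,\tag{7}$$
$$\sum_{i=1}^k\mathbb E[\Psi_i^2\,v_1(x_i)^2]\le Q/1200,\tag{8}$$
$$\mathbb E\Psi^4\le\exp(0.11M2^M).\tag{9}$$

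*Proof.* The products $\prod_ig_{j_i}(x_i)$ are orthogonal, with squared norms $\prod_i\sigma_{j_i}$. By (6), $k\sigma_j\le2^j/(100M)$ for $j\ge1$.

Let $m\le k$, and choose $j_1,\dots,j_m$ independently, each equal to $j$ with probability $\sigma_j/\sigma$. The mean and variance of $\tau(\mathbf j)$ are at most
$$\sum_{j=1}^Mk\sigma_j2^{-j}\le\frac1{100}\qquad\text{and}\qquad\sum_{j=1}^Mk\sigma_j4^{-j}\le\frac1{100M}$$
respectively. Chebyshev's inequality gives
$$\sum_{\substack{\mathbf j\in\{0,\dots,M\}^m\\\tau(\mathbf j)>1/2}}\ \prod_{i=1}^m\sigma_{j_i}\le\frac{\sigma^m}{100M(0.49)^2}\le\frac Q{24M}.\tag{10}$$

*Proof of (7).* By (10), $\mathbb E(\Phi-\Psi)^2\le Q/24$. Lemma 6(3) and the triangle inequality give $\mathbb E[f^2\mid x_p=1]\le4$, so $\mathbb E[f^2x_p]\le4\beta(p)$. Hence
$$\mathbb E[\Phi^2\mathbf 1_{\Omega^c}]\le\sum_p\sum_{i<i'}\mathbb E[\Phi^2x_{i,p}x_{i',p}]\le16k^2Q\sum_p\beta(p)^2=o(Q).$$
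The triangle inequality in $L^2$ now gives
$$\|\Psi\mathbf 1_\Omega\|_2\ge\big(1-24^{-1/2}-o(1)\big)\sqrt Q.$$
Since $(1-24^{-1/2})^2>0.63$, this proves (7).

*Proof of (8).* Writing $\mathbf j'=(j_{i'})_{i'\ne i}$, we have
$$\Psi_i=\sum_{\mathbf j'}a(\mathbf j')\prod_{i'\ne i}g_{j_{i'}}(x_{i'}),\qquad a(\mathbf j')=\sum_{j:\ \tau_j+\tau(\mathbf j')\le1}g_j(0).$$
Recall that $g_0(0)=1$, $\tau_0=0$, and $g_j(0)=-1/M$ for $j\ge1$. Thus $0\le a(\mathbf j')\le1$. If $\tau(\mathbf j')\le\frac12$, then every $j$ is allowed, and $a(\mathbf j')=f(0)=0$. So (10) gives $\mathbb E\Psi_i^2\le Q/(24M)$.

The function $\Psi_i$ is independent of $x_i$, and $k\,\mathbb Ev_1^2\le M/50$ by (6). This proves (8).

*Proof of (9).* Expand $\Psi^4$, factor each expectation over $i$, take absolute values, and then drop the truncation. This gives
$$\mathbb E\Psi^4\le\Big(\sum_{0\le j_1,j_2,j_3,j_4\le M}|\mathbb E\,g_{j_1}g_{j_2}g_{j_3}g_{j_4}|\Big)^k.$$
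The term with all indices zero is $1$. Terms with exactly one nonzero index vanish.

There are $11$ ways to choose a set of $\nu\ge2$ positions for the nonzero indices. Each choice gives $M^\nu$ terms. By Hölder's inequality and (6), each such term is at most $M^{-\nu}\cdot M2^M/(100k)$. The inner sum is therefore at most $1+0.11M2^M/k$, and (9) follows. $\square$

### 2.4. Return to the integers

For $n\in\mathcal A$ let $x_{i,p}(n)=\mathbf 1_{p\mid n+b_i}$. This configuration lies in $\Omega$, because no prime of $\mathcal P$ divides a difference of two shifts. For a function $F$ of $(x_1,\dots,x_k)$, write $F(n)$ for its value at this configuration.

**Lemma 8.** *If $F$ is $\Psi^2$, $\Psi^4$ or $\Psi_i^2v_1(x_i)^2$, then*
$$\Big|\sum_{n\in\mathcal A}F(n)-N\,\mathbb E[F\mid\Omega]\Big|\le N/L^2.$$

*Proof.* Call $\prod_{i:\,j_i\ne0}v_{j_i}(x_i)$ a *block* if $\tau(\mathbf j)\le1$. A block has at most $2^M$ factors.

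Each of $1$, $\Psi$, $\Psi_i$ and $v_1(x_i)$ is a linear combination of blocks. In each case, the blocks with a given support $\{i:j_i\ne0\}$ have coefficients of total absolute value at most $1$. So all the coefficients together have total absolute value at most $(k+1)^{2^M}$. Put $J=4\cdot2^M$. Then $F$ is a combination of products of four blocks, with coefficients of total absolute value at most $(k+1)^J$.

A product of four blocks has at most $J$ factors $v_j(x_i)$, and at most four for each $i$. Expand every factor by Lemma 6(4). Each resulting term is a coefficient of size at most $A^J$ times a monomial
$$\prod_{i=1}^k\prod_{p\mid d_i}x_{i,p}.$$
Here $d_i$ is the least common multiple of the integers $m$ chosen in the factors with index $i$. Since each block has $\tau(\mathbf j)\le1$, we have $d:=d_1\cdots d_k\le X^{4/20}$.

If the $d_i$ are not pairwise coprime, the monomial vanishes on $\Omega$ and contributes to neither side. Otherwise $d\in\mathcal D$, and by (3) the monomial has error at most $R(d)$.

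A given $d\in\mathcal D$ arises from at most $(15J)^{\omega(d)}\le K^{\omega(d)}$ terms. Indeed, a term is determined by choosing, for each $p\mid d$, one of at most $J$ indices $i$ and a nonempty subset of the factors with that index.

By (1), the total error is at most $(A(k+1))^JN\exp(-L^{1/3})$. This is at most $N/L^2$, because $J\le4L^{1/10}$. $\square$

*Proof of Proposition 5.* Let $\mathcal G$ be the set of $n\in\mathcal A$ for which every $n+b_i$ is divisible by a prime of $\mathcal P$. If $n\in\mathcal A\setminus\mathcal G$, then $x_i(n)=0$ for some $i$, and for that $i$ we have $\Psi(n)^2=\Psi_i(n)^2v_1(x_i(n))^2$. Hence
$$\sum_{n\in\mathcal G}\Psi(n)^2\ge\sum_{n\in\mathcal A}\Psi(n)^2-\sum_{i=1}^k\sum_{n\in\mathcal A}\Psi_i(n)^2v_1(x_i(n))^2.$$

For $F\ge0$, (2) gives $\mathbb E[F\mathbf 1_\Omega]\le\mathbb E[F\mid\Omega]\le2\,\mathbb EF$. So Lemmas 7 and 8 yield
$$\sum_{n\in\mathcal G}\Psi(n)^2\ge N\Big(0.6Q-\frac Q{600}-\frac{k+1}{L^2}\Big)\ge\frac N2$$
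and
$$\sum_{n\in\mathcal A}\Psi(n)^4\le3N\exp(0.11M2^M).$$
By Cauchy–Schwarz,
$$|\mathcal G|\ge\frac N{12}\exp(-0.11M2^M)\ge N\exp(-3^M).$$
The last step uses $M2^M\le3^M$ and $\log12<0.89\cdot3$. $\square$

## 3. Proof of Theorem 4

We use the following consequence of Mertens' theorem, valid for $S\ge1$:
$$\sum_{d\le X}\frac{\mu^2(d)S^{\omega(d)}}{\varphi(d)}\le\prod_{p\le X}\Big(1+\frac S{p-1}\Big)\le\exp(O(S\log L)).\tag{11}$$
Note also that $\exp(-3^M)=X^{-o(1)}$ for $M\le\frac1{10}\log L$.

### 3.1. Reduced residues

For $1\le q\le X$ put
$$W=\prod_{p\le L/4,\ p\nmid q}p\le4^{L/4}\le X^{2/5}.\tag{12}$$

**Lemma 9.** *For every $r\bmod W$ and all shifts allowed in Proposition 5, hypothesis (1) holds with*
$$\mathcal A=\{1\le n\le X:(n,q)=1,\ n\equiv r\ (\mathrm{mod}\ W)\},\qquad N=\frac{\varphi(q)X}{qW},$$
*$\kappa=0$, and $\mathcal E$ the set of primes dividing $qW$.*

*Proof.* As in [HLS, §5], detect $(n,q)=1$ by Möbius inversion. For $d\in\mathcal D$, the other conditions on $n$ define one class modulo $dW$, and $(dW,q)=1$. The count in $R(d)$ is therefore
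$$\sum_{e\mid q}\mu(e)\Big(\frac X{edW}+O(1)\Big)=\frac Nd+O(2^{\omega(q)}).$$
So $R(d)\le X^{o(1)}$. By (11), the left side of (1) is at most $X^{1/5+o(1)}$, whereas $N\ge X^{3/5-o(1)}$. $\square$

*Proof of Theorem 4(a).* For $r\bmod W$ let
$$\mathcal H_r=\{b\in\mathcal H:(r+b,W)=1\}.$$
The average of $|\mathcal H_r|$ over $r$ is
$$|\mathcal H|\frac{\varphi(W)}W\le\lambda L\frac{\varphi(qW)}{qW}\le\lambda L\prod_{p\le L/4}\Big(1-\frac1p\Big)\le\frac{\lambda L}{\log L}.$$
Thus at least half of the classes $r$ have $|\mathcal H_r|\le2\lambda L/\log L$.

Take $M=\lceil2\lambda/c_0\rceil$, which is at most $\frac1{10}\log L$ if $c$ is small. In each such class apply Lemma 9 and Proposition 5 to the shifts $\mathcal H_r$. In total we obtain at least
$$\tfrac12\exp(-3^M)\frac{\varphi(q)}qX=X^{1-o(1)}$$
integers $n$ coprime to $q$.

For each of them, every $n+b$ with $b\in\mathcal H$ is divisible by a prime $\le X^{1/20}$. For $b\notin\mathcal H_r$, that prime divides $W$. So if $n+b$ is prime, it is at most $X^{1/20}$. This happens for at most $|\mathcal H|X^{1/20}$ values of $n$. Discarding them leaves a proportion at least $\frac14\exp(-3^M)$, which is at least $\delta(\lambda)$ if $C$ is large. $\square$

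### 3.2. Primes

*Proof of Theorem 4(b).* Put
$$\Delta(m)=\max_{(a,m)=1}\Big|\#\{p\in I:p\equiv a\ (\mathrm{mod}\ m)\}-\frac{\pi(I)}{\varphi(m)}\Big|.$$
Trivially $\Delta(m)\ll X/\varphi(m)$ for $m\le X$.

Apply (F2) at each endpoint of $I$ that exceeds $X^{3/4}$. A smaller endpoint contributes $O(X^{3/4}L)$ to $\sum_{m\le X^{1/4}}\Delta(m)$. We obtain a set $\mathcal E_0$ of at most two primes and an absolute $c_2>0$ such that
$$\sum_{\substack{m\le X^{1/4}\\p\mid m\Rightarrow p\notin\mathcal E_0}}\Delta(m)\ll Xe^{-c_2\sqrt L}.\tag{13}$$

In this proof, let $W$ be the product of the primes $p\le L^{1/4}$ outside $\mathcal E_0$. Then $W\le\exp(O(L^{1/4}))$ and $\varphi(W)/W\ll1/\log L$. Let $\mathcal E$ consist of $\mathcal E_0$ and all primes dividing an element of $\mathcal H$. Since $|\mathcal H|\le\lambda L$, we have $|\mathcal E|\le L^3$.

For a reduced class $r\bmod W$, take
$$\mathcal A=\{p\in I:p\equiv r\ (\mathrm{mod}\ W)\},\qquad N=\frac{\pi(I)}{\varphi(W)},\qquad\kappa=1.$$
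For shifts in $\mathcal H$ and $d\in\mathcal D$, the conditions in $R(d)$ define one reduced class modulo $dW$. Hence $R(d)\le\Delta(dW)$. Cauchy–Schwarz, (11) and (13) bound the left side of (1) by
$$\ll\Big(X\sum_{d\le X}\frac{\mu^2(d)K^{2\omega(d)}}{\varphi(d)}\Big)^{1/2}\big(Xe^{-c_2\sqrt L}\big)^{1/2}\le X\exp\Big(O(L^{1/4}\log L)-\frac{c_2}2\sqrt L\Big).$$
Since $N\ge X\exp(-O(L^{1/4}))$, hypothesis (1) holds.

Define $\mathcal H_r$ as before. The average of $|\mathcal H_r|$ over the reduced classes $r$ is
$$\sum_{b\in\mathcal H}\ \prod_{p\mid W,\ p\nmid b}\Big(1-\frac1{p-1}\Big)\le\frac{\varphi(W)}W\sum_{b\in\mathcal H}\frac{|b|}{\varphi(|b|)}\ll\frac{\lambda L}{\log L}.$$
So, if $c$ is small, Proposition 5 applies to $\mathcal H_r$ for at least half of these classes, with a common $M=O(\lambda)$. It produces at least $\frac12\exp(-3^M)\pi(I)$ primes $n\in I$ for which every $n+b$ is divisible by a prime $\le X^{1/20}$. We discard at most $|\mathcal H|X^{1/20}$ of them, as in part (a). $\square$

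## 4. Proofs of Theorems 1 and 3

Replacing $\lambda$ by $2\lambda$ only changes the constants $c$ and $C$.

*Proof of Theorem 1(a).* Take $X=q$ and
$$\mathcal H=\{hq:\ h\in\mathbb Z,\ 0\le hq<\lambda\varphi(q)\log q\}.$$
For large $q$ we have $|\mathcal H|\le2\lambda\frac{\varphi(q)}q\log q$. If $1\le n\le q$, $(n,q)=1$ and $n+\mathcal H$ contains no prime, then $p(q,n)>\lambda\varphi(q)\log q$. Apply Theorem 4(a) with $2\lambda$. The bound for $P(q)$ is the case $\lambda=c\log_2q$. $\square$

*Proof of Theorem 1(b).* Take
$$X=(h+1)q,\qquad I=(hq,(h+1)q],\qquad\mathcal H=\{-jq:1\le j\le h\}.$$
Since $h\le\log q\log_2q$, the prime number theorem gives $\pi(I)\sim q/\log q$, and so $\pi(I)\ge X/L^3$. Also
$$\sum_{j\le h}\frac{jq}{\varphi(jq)}\le\frac q{\varphi(q)}\sum_{j\le h}\frac j{\varphi(j)}\le\frac{2hq}{\varphi(q)}\le2\lambda L.$$
Apply Theorem 4(b) with $2\lambda$, and discard the $O(\log q)$ primes dividing $q$. Each remaining prime is the least prime of its reduced class modulo $q$. $\square$

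*Proof of Theorem 3.* Apply Theorem 4(a) with $q=1$ and $\mathcal H=-(B\cap[0,X])$. The integers it produces lie outside $\mathbb P+B$.

If $B(X)/\log X$ does not tend to infinity, then for some fixed $\lambda\ge1$ this applies at arbitrarily large $X$. The lower density of $\mathbb P+B$ is then at most $1-\delta(\lambda)<1$. $\square$

## 5. Proof of Theorem 2

Instead of averaging over $r\bmod W$, we choose it by the Erdős–Rankin construction, as in [Po] and [O1]. Take $X=q$ and let $W$ be as in (12). For a small absolute constant $\eta>0$ put
$$z=\exp\Big(\frac23\,\frac{\log L\log_3L}{\log_2L}\Big),\qquad H=\Big\lfloor\eta\,\frac{\varphi(q)}q\,\frac{L\log L\log z}{\log_2L}\Big\rfloor.$$
The hypothesis of the theorem says that $\omega(q)\le z^{3/4}$. Since $\varphi(q)/q\gg1/\log L$, we have $L\le H\le L(\log L)^2$ for large $q$.

Let $\mathcal S$ be the set of integers $h\in[1,H]$ that are not divisible by any prime $p\mid W$ with $p>z$. The number of $h\in\mathcal S$ with a prime factor exceeding $L/4$ is at most
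$$H\sum_{L/4<p\le H}\frac1p\ll H\,\frac{\log_2L}{\log L}.$$

Every other element of $\mathcal S$ is composed of primes that are at most $z$ or divide $q$. There are at most $\pi(z)+\omega(q)\le\pi(2z)$ such primes. Replacing the $i$-th of them by the $i$-th prime maps these elements injectively into the $2z$-smooth integers up to $H$. Here
$$u=\frac{\log H}{\log2z}\sim\frac32\,\frac{\log_2L}{\log_3L},$$
so (F3) bounds their number by $H(\log L)^{-3/2+o(1)}$. Therefore $|\mathcal S|\ll H\log_2L/\log L$.

Choose $r\equiv0\pmod p$ for the primes $p\mid W$ with $p>z$, and choose $r$ uniformly at random modulo the product of the remaining primes dividing $W$. If $1\le h\le H$ and $(r+qh,W)=1$, then $h\in\mathcal S$. So the expected number of $h\in[0,H]$ with $(r+qh,W)=1$ is at most
$$1+|\mathcal S|\prod_{p\le z,\ p\nmid q}\Big(1-\frac1p\Big)\ll1+H\,\frac{\log_2L}{\log L}\cdot\frac q{\varphi(q)\log z}\ll1+\eta L.$$
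If $\eta$ is small enough, some $r$ leaves at most $c_0L/11$ such $h$.

Apply Lemma 9 and Proposition 5 to the corresponding shifts $qh$, with $M=\lfloor\frac1{10}\log L\rfloor$. We obtain at least $q^{3/5-o(1)}$ integers $n\in[1,q]$, coprime to $q$, such that each of $n,n+q,\dots,n+Hq$ has a prime factor at most $q^{1/20}$.

Choose such an $n$ with $n>q^{1/20}$. All these numbers are then composite, and hence
$$P(q)\ge p(q,n)>Hq\gg\varphi(q)\log q\,\frac{(\log_2q)^2\log_4q}{(\log_3q)^2}.\qquad\square$$

**What remains open.** The expected proportion in Theorem 1(a) is $e^{-\lambda}$, and Granville and Pomerance conjectured that $P(q)\gg\varphi(q)(\log q)^2$ (see [LPS, §2]). We prove neither statement.
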